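\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2.5cm,vmargin=2cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf 1}
\newcommand{\B}{\mathbf B}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wei}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Cross-Diffusion, Three Species, Blow-Up]{Cross-Diffusion Equations of Three Species: Self-Similar Solutions and Finite Time Blow-Up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth positive solutions of the Shigesada-Kawasaki-Teramoto system of three competing species can become unbounded in finite time. This happens in every smooth bounded domain of large dimension $n$, for arbitrary linear diffusion rates and Lotka-Volterra terms, with unit self-diffusion and suitable cross-diffusion coefficients of order $n^{-1/2}$. In particular, it happens for systems that have an entropy and global weak solutions. The singularity is asymptotically discretely self-similar. We construct it from a rotating wave of a complex Burgers equation, which appears near two non-real sonic points as $n\to\infty$.
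\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $\Omega\subset\R^n$ be a smooth bounded domain with outward normal $\nu$. The model of Shigesada, Kawasaki and Teramoto \cite{SKT}, written for $N$ species, is
\begin{equation}\label{SKT}
\left\{\begin{aligned}
\partial_tu_i&=\Delta\Big[\Big(d_i+\sum_{j=1}^Na_{ij}u_j\Big)u_i\Big]+u_i\Big(b_{i0}-\sum_{j=1}^Nb_{ij}u_j\Big)&&\text{in }\Omega\times(0,\infty),\\
\partial_\nu u_i&=0&&\text{on }\partial\Omega\times(0,\infty),\\
u(\cdot,0)&=u_0&&\text{in }\Omega.
\end{aligned}\right.
\end{equation}
Here $u_i\ge0$ is the density of species $i$ and $d_i>0$ is its rate of random dispersal. The self-diffusion coefficients $a_{ii}\ge0$ and the cross-diffusion coefficients $a_{ij}\ge0$, $i\ne j$, measure how strongly individuals avoid crowding. The diffusion matrix is strictly diagonally dominant after a diagonal change of basis, so Amann's local theory applies.

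\begin{theorem}[\cite{A1,A2}]\label{local}
Let $p>n$, $p\geq 2$, and let $u_0\in W^{1,p}(\Omega)$ be non-negative. Then \eqref{SKT} has a unique maximal solution
$u\in C([0,t_{\max}),W^{1,p}(\Omega))\cap C^\infty(\overline\Omega\times(0,t_{\max}))$.
\end{theorem}

The basic question about \eqref{SKT} is whether $t_{\max}$ can be finite. For two species with $a_{21}=0$, it is infinite when $n=2$ by Lou-Ni-Wu \cite{LNW}, and for all $n$ when $a_{11}>0$ by Hoang-Nguyen-Phan \cite{HNP}. The latter paper, which is our starting point, singles out the alternative between global existence and blow-up for the fully coupled model. Further triangular systems are treated in \cite{GMT,BDD,Ber}. For fully coupled systems of several species, global smooth solutions are known in perturbative regimes \cite{DM} and under structural restrictions \cite{Le1,Le2}.

Much more is known about weak solutions. Following Chen-J\"ungel \cite{CJ}, Chen-Daus-J\"ungel \cite[Theorem 1]{CDJ} used the entropy $\sum_i\int u_i\log u_i$ to construct global weak solutions when $b_{i0},b_{ij}\ge0$ and self-diffusion dominates, in the sense that
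\begin{equation}\label{weak}
a_{ii}>\frac14\sum_j\big(\sqrt{a_{ij}}-\sqrt{a_{ji}}\big)^2\quad\text{for all }i.
\end{equation}
For three species, the exact range of such entropy estimates was recently found by Du-Huang \cite{DH}. Partial regularity of weak solutions is proved in \cite{BRZ} under the assumption that they are bounded. We have not found in the literature any example of blow-up for \eqref{SKT}.

We prove that blow-up occurs with three species, even when cross-diffusion is arbitrarily weak compared with self-diffusion. From now on $N=3$, and species are indexed modulo $3$.

\begin{theorem}\label{main}
There exist $n_0$ and positive numbers $a_n^+,a_n^-,\kappa_n$, $n\ge n_0$, such that $\sqrt n\,a_n^\pm$ and $\sqrt n\,\kappa_n$ have finite positive limits and the following holds. Let $n\ge n_0$, $\kappa=\kappa_n$, and
\begin{equation}\label{coef}
a_{ii}=1,\qquad a_{i,i+1}=a_n^+,\qquad a_{i,i-1}=a_n^-.
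\end{equation}
Let $d_i>0$, $b_{i0},b_{ij}\in\R$, the smooth bounded domain $\Omega\subset\R^n$ and $x_0\in\Omega$ be arbitrary. Then there is a strictly positive $u_0\in C^\infty(\overline\Omega)$ for which $t_{\max}<\infty$. Moreover, for some $C>0$ and $i=1,2,3$,
\[
C^{-1}\le\Big(|x-x_0|+(t_{\max}-t)^{\frac1{2+\kappa}}\Big)^{\kappa}\,u_i(x,t)\le C\quad\text{in }\Omega\times[0,t_{\max}).
\]
\end{theorem}

The coefficients \eqref{coef} satisfy \eqref{weak} for large $n$. Thus the entropy structure does not imply boundedness. Nor can a smallness condition on the ratios $a_{ij}/a_{ii}$ give global smooth solutions for all data, unless it depends on the dimension. Our solution stays bounded in $L^p(\Omega)$ for $p<n/\kappa_n$, a number of order $n^{3/2}$, whereas in \cite{HNP} an $L^p$-bound with $p>n+2$ prevents blow-up. Adding species with zero density gives blow-up for every $N\ge3$. The number $n_0$ is not explicit, and the coefficients $a_n^\pm$ are selected by the proof.

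The heart of the matter is the system without lower order terms,
\begin{equation}\label{hom}
u_t=\Delta P(u),\qquad P_i(u)=u_i\sum_ja_{ij}u_j.
\end{equation}

\begin{theorem}\label{profile}
There are $n_0,a_n^\pm,\kappa_n$ with the asymptotics stated in Theorem \ref{main}, and $\Lambda>1$, with the following property. Put $\kappa=\kappa_n$, $q=2+\kappa$ and $\rho=|x|+|t|^{1/q}$. For $n\ge n_0$, the system \eqref{hom}, \eqref{coef} has a positive radial solution $u_*$ on $\R^n\times(-\infty,0)$ such that
\[
u_*(x/\Lambda,t/\Lambda^q)=\Lambda^\kappa u_*(x,t),\qquad u_{*,i}\ge C_n^{-1}\rho^{-\kappa},\qquad|\nabla^j\partial_t^lu_*|\le C_n\rho^{-\kappa-j-ql}
\]
for $j+2l\le10$. The ratios $u_{*,i}/u_{*,j}$ are $1+O(n^{-1/2})$, uniformly in $(x,t)$.
\end{theorem}

Singular solutions of other parabolic systems were found by Star\'a-John \cite{SJ}, Pierre-Schmitt \cite{PS} and Mooney \cite{Mo}. There the equation is fitted to a chosen solution. We cannot do this, since \eqref{hom} has only nine coefficients. We use the dimension as a large parameter instead.

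On radial functions in high dimension, the Laplacian is mainly a transport towards the origin. The three modes of \eqref{hom} travel at speeds given by the eigenvalues of $DP$. Each has a sonic point, at which it is at rest in similarity variables. When $a_n^+\ne a_n^-$, two of these points are not real. We continue the solution into the complex plane and find, near each of them, a viscous Burgers equation whose coefficient is supplied by the other. This pair of equations sustains a rotating wave, and the wave drives the mean density upwards at a definite rate.

Several ingredients have precedents. Spiralling self-similar solutions are used in \cite{Mo}, and singularities of the complex Burgers equation are studied by Pol\'a\v cik-\v Sver\'ak \cite{PoS}. Gaining damping in similarity variables by taking many derivatives is an idea used by Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS}. The Burgers profile is found by a subharmonicity argument going back to Hartogs, and the localization follows the usual scheme of gluing in weighted spaces with a generic weight.

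Theorem \ref{profile} is proved in Section \ref{sec2}, apart from a lemma on an ordinary differential equation which is proved in Appendix \ref{app}. Theorem \ref{main} is deduced in Section \ref{sec3}. The mechanism needs non-real eigenvalues and a large dimension. It therefore gives no information on two species, on systems with detailed balance, or on $n\le3$.

\section{Self-Similar Solutions of Cross-Diffusion Equations}\label{sec2}

\subsection{The limit of large dimension}

Let $\one=(1,1,1)$, $\T=\R/2\pi\mathbb Z$ and $\wei y=(1+|y|^2)^{1/2}$. Put
\[
\delta=\sqrt{2/n},\qquad a_n^\pm=2\delta B^\pm,\qquad(\B u)_i=B^+u_{i+1}+B^-u_{i-1},
\]
so that $A(U):=\frac12DP(U)=\operatorname{diag}(U+\delta\B U)+\delta\operatorname{diag}(U)\B$. Given $\omega,g>0$, we set $\gamma=\delta g$ and look for
\begin{equation}\label{ansatz}
u=e^{\gamma\tau}U(y,\omega\tau),\qquad t=-\frac{e^{-(1+\gamma)\tau}}{1+\gamma},\qquad\sigma:=1+\delta y=\frac{e^\tau|x|^2}{4n},
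\end{equation}
where $U(y,\ph)$ is defined for $y\ge-1/\delta$ and $\ph\in\T$. Since $\Delta=\frac12e^\tau(\partial_\sigma+\delta^2\sigma\partial_\sigma^2)$ on radial functions, \eqref{hom} becomes
\begin{equation}\label{Eq}
\mathcal E(U):=\omega U_\ph+\delta gU+yU_y-\delta^{-1}(A(U)-I)U_y-\sigma(A(U)U_y)_y=0.
\end{equation}
If $U_i=e^{\delta v_i}$, the limit of $\delta^{-1}\mathcal E(U)=0$ as $\delta\to0$ is
\begin{equation}\label{lim}
\omega v_\ph+yv_y+g\one=v_{yy}+F(v)_y,\qquad F_i(v)=\tfrac12v_i^2+(B^++B^-)v_i+(\B v)_i.
\end{equation}

We call $w$ \emph{cyclic} if $w_{i+1}(y,\ph)=w_i(y,\ph+2\pi/3)$. We write $w\in\mathcal S^p$ if $|\partial_y^jw|\le C_j\wei y^{p-j}$ for all $j\ge0$. Let $\dot F_i(v)=2v_i+v_{i+1}+v_{i-1}$; this is the derivative of $F$ when $B^+$ and $B^-$ increase at the same rate.

\begin{theorem}\label{wave}
There exist $\omega,g>0$, $B^+>B^->0$ and a real cyclic solution $v$ of \eqref{lim} on $\R\times\T$ with the following properties.
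\begin{itemize}
\item[(i)] $v_\ph\not\equiv0$ and $v+g\log\wei y\one\in\mathcal S^0$.
\item[(ii)] Let $h$ be real and cyclic, with $e^{y^2}h$ a polynomial in $y$ and $e^{\pm i\ph}$. Then there are $\dot B,\dot g\in\R$ and a real cyclic $\dot v$ with $|\dot v|+|\dot v_y|\le C\wei y$ such that
\[
\omega\dot v_\ph+y\dot v_y+\dot g\one-\dot v_{yy}-\big(DF(v)\dot v+\dot B\dot F(v)\big)_y=h_y.
\]
\end{itemize}
\end{theorem}

The proof, which occupies the next two subsections, starts from a special solution of the complex Burgers equation. Consider a sector
\[
\Sigma=\{z:|z|>R_0,\ -9\pi/8<\arg z<\pi/8\}.
\]
A holomorphic function on $\Sigma$ is \emph{temperate} if it and its derivative grow at most polynomially at both ends of the real axis. Powers of $iz$ are principal.

\begin{lemma}\label{ode}
There exist $\omega>0$, $C_*\in\C\setminus\{0\}$, $R_0>0$ and a holomorphic $V$ on $\Sigma$ such that, with $\mu=i\omega$,
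\begin{equation}\label{burgers}
V''+(V-z)V'=\mu V
\end{equation}
and $V=C_*(iz)^{-\mu}+O(|z|^{-1/2})$. Moreover, for each integer $k\equiv1\pmod3$, the equation
\[
\mathcal A\eta:=\eta''+(V-z)\eta'+V'\eta=k\mu\eta
\]
has no temperate solution other than $0$.
\end{lemma}

The proof is in Appendix \ref{app}. We fix these $\omega,\mu,C_*,V$ for the rest of the section.

\subsection{Linear estimates in the complex plane}

Let $\e=1/100$ and $\psi(s)=\e\wei s^{1-\e}$. For large $K$, define
\[
\D=\{\xi\in\C:\Im\xi<\psi(\Re\xi)\},\quad\D^+=\D+iK,\quad\D^-=\{\bar y:y\in\D^+\},\quad\D_K=\D^+\cap\D^-.
\]
We identify $\D^+$ with $\D$ through $\xi=y-iK$. Put
\[
\lambda_\pm=\pm iK,\qquad\lambda_0=cK,\qquad\varpi(y)=1+|y|/K,
\]
where $c\in\C$ is within distance $1/4$ of $[3,4]$. Implicit constants do not depend on $K$ or $c$.

A \emph{function on} one of these domains means a continuous function of $(y,\ph)$ which is holomorphic in $y$. We put $H^*(y,\ph)=\overline{H(\bar y,\ph)}$ and $\vartheta=e^{2\pi i/3}$. We say that $H$ has \emph{type} $l$ if $H(y,\ph+2\pi/3)=\vartheta^lH(y,\ph)$.

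For $H$ of polynomial growth and $0<a\le1$, let
\[
\mathcal G_aH(y)=(2\pi a)^{-1/2}\int e^{-(y-y')^2/2a}H(y')\,dy'.
\]
The integral is over any graph in the domain with slope at most $\e$. By Cauchy's theorem the choice is irrelevant. Let $d(y)$ be the distance to the boundary. Let $L$ be either $\wei{y-iK}$ (on $\D^+$ or $\D_K$) or $K\varpi$ (on $\D_K$). Then, for $0\le p\le1$,
\begin{equation}\label{heat}
|H|\le L^p\quad\Longrightarrow\quad|\partial_y^l\mathcal G_aH(y)|\lesssim L(y)^p\big(\sqrt a+d(y)\big)^{-l}.
\end{equation}
To see this, use the graph through $y$ which is a vertical translate of the boundary for $\D^+$, and a multiple of $K+\psi$ for $\D_K$. On it, $d(y')\gtrsim d(y)/\wei{y-y'}$. If $d(y)\le\sqrt a$, differentiate the kernel. Otherwise, move the derivatives onto $H$ and use Cauchy's estimates.

We want to invert $D_\lambda=\omega\partial_\ph+(y-\lambda)\partial_y-\partial_y^2$. Set
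\[
y_s=\lambda+e^{-s}(y-\lambda),\qquad a_s=1-e^{-2s},\qquad\widehat H(\ph)=\mathcal G_1H_y(\lambda,\ph),
\]
and define
\begin{equation}\label{Tdef}
T_\lambda H=\int_0^\infty\Big[\mathcal G_{a_s}H_y(y_s,\ph-\omega s)-\widehat H(\ph-\omega s)\Big]ds+\omega^{-1}\partial_\ph^{-1}\widehat H.
\end{equation}
Here $\partial_\ph^{-1}$ is the mean-zero primitive of the mean-zero part. The map $f\mapsto\mathcal G_{a_s}f(y_s)$ is the Ornstein-Uhlenbeck semigroup centred at $\lambda$. Hence
\begin{equation}\label{DT}
D_\lambda T_\lambda H=H_y-\frac1{2\pi}\int_\T\widehat H\,d\ph,
\end{equation}
and the last term vanishes if $H$ has type $\pm1$. We write $T_0,T_\pm,D_0,D_\pm$ when $\lambda=\lambda_0,\lambda_\pm$.

The domains are curved so that $y_s$ leaves the boundary quickly. For $0\le b\le1$ we have $b\psi(t)\le b^\e\psi(bt)$, and so $\psi(bt)-b\psi(t)\ge\e(1-b)\psi(bt)$. Together with $|\psi'|\le\e$, this gives
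\begin{equation}\label{outflow}
d(y_s)\gtrsim\min(s,1)\,L(y_s)^{1-\e},
\end{equation}
where $L=\wei{y-iK}$ if $\lambda=\lambda_+$, and $L=K\varpi$ if $\lambda=\lambda_0$. On $\D^+$ with $\lambda=\lambda_+$ we also have $d(y_s)\gtrsim e^{-s}d(y)$.

\begin{lemma}\label{Tbounds}
\begin{itemize}
\item[(a)] If $H$ has type $1$ and $|H|\le\wei\xi^{1-3\e}$ on $\D^+$ or on $\D_K$, then $|T_+H|\lesssim1$ there.
\item[(b)] If $|H|\le\varpi^{1/2}$ on $\D_K$, then $|T_0H|\lesssim K^{3\e-1}\varpi^\e$.
\item[(c)] If $H$ has type $1$ and $|H|\le\varpi^{1/2}$ on $\D^-$, then $|T_+H|\lesssim K^{3\e-1}$ on $\D_K$.
\item[(d)] There is a linear, type-preserving splitting $H=\Pi^+H+\Pi^-H$ of the functions with $|H|\le\varpi^{2\e}$ on $\D_K$, such that $\Pi^\pm H$ is a function on $\D^\pm$ and $|\Pi^\pm H|\lesssim\varpi^{3\e}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use \eqref{heat}, \eqref{outflow} and $\int_0^1(\sqrt s+sL^{1-\e})^{-1}ds\lesssim L^{2\e-1}$.

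(a) Let $s_1=1+\log\wei\xi$. The first term of the integrand in \eqref{Tdef} contributes $O(\wei\xi^{-\e})$ on $[0,1]$, and is $O(\wei{e^{-s}\xi}^{-2\e})$ on $[1,s_1]$. The function $\widehat H$ is bounded and has mean zero, so its integral over $[0,s_1]$ is bounded. For $s\ge s_1$ the whole integrand is $O(e^{s_1-s})$.

(b) Let $s_1=1+\log\varpi(y)$. The first term contributes $O(K^{2\e-1})$ on $[0,1]$, and is $O(K^{\e-1}\varpi(y_s)^{\e-1/2})$ on $[1,s_1]$. The second contributes $O(s_1/K)$ on $[0,s_1]$. For $s\ge s_1$ the integrand is $O(K^{2\e-1}e^{s_1-s})$.

(c) The disc $|\xi|<K$ lies in $\D^-$. Hence $|H-H(iK,\cdot)|\lesssim(\wei\xi/K)^{1-3\e}$, and (a) applies.

(d) Cauchy's formula with the kernel $(y'-y)^{-1}-(y')^{-1}$ expresses $H-H(0,\cdot)$ as the sum of two integrals, along curves close to the upper and the lower boundary. Let $\Pi^+H$ be the first, and let $\Pi^-H$ be the second plus $H(0,\cdot)$. If $\Im y\le0$, then $|y'-y|\gtrsim K+|\Re(y'-y)|+|\Im y|$ on the upper curve. This gives $|\Pi^+H|\lesssim\varpi^{2\e}(1+\log\varpi)$. The same bound holds for $\Pi^-H$ if $\Im y\ge0$. The remaining points lie in $\D_K$, where $\Pi^\pm H=H-\Pi^\mp H$.
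\end{proof}

Let $E$ be the Banach space of functions $G$ of type $1$ on $\D$ with $G(0,\cdot)=0$ and norm $\sup\wei\xi^{-1/2}|G|$. In the variable $\xi$, the function $Y=T_+G$ does not depend on $K$. From now on, $K\to\infty$ along the sequence
\begin{equation}\label{phase}
\omega\log(2K)\equiv\theta\pmod{2\pi},
\end{equation}
where $\theta$ will be chosen later.

\begin{lemma}\label{outer}
Let $\|G\|_E\le1$. Then $Y=T_+G$ is bounded and H\"older continuous on $\D\times\T$ with exponent $\beta=1/15$. The limit $\cY(\zeta,\ph)=\lim Y(K\zeta,\ph)$ exists locally uniformly in $\Im\zeta<0$. These statements are uniform in $G$. If $Y_k$ is the $k$-th Fourier coefficient of $Y$, then that of $\cY$ is
\begin{equation}\label{fourier}
e^{-ik\theta}(i\zeta/2)^{-k\mu}\lim_{\xi\to-i\infty}(i\xi)^{k\mu}Y_k(\xi).
\end{equation}
\end{lemma}

\begin{proof}
Boundedness is Lemma \ref{Tbounds}(a). Differentiating \eqref{Tdef} gives
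\[
|Y_\xi|\lesssim\wei\xi^{1/2}\int_0^1\big(d+\sqrt s+s\wei\xi^{1-\e}\big)^{-2}ds+\wei\xi^{-1}\lesssim d^{-4/5}\wei\xi^{-1/5},
\]
because $\int_0^1(\sqrt s+sL)^{-6/5}ds\lesssim L^{-4/5}$ and $d\lesssim\wei\xi$. So $Y$ is $\frac15$-H\"older in $\xi$, and it changes by $O(h^{1/5})$ between $\xi$ and $\xi-ih\wei\xi$ for $0<h\le1/2$. At the latter point, Cauchy's estimates and the equation
\[
\omega Y_\ph+\xi Y_\xi=Y_{\xi\xi}+G_\xi
\]
give $|Y_\ph|\lesssim h^{-2}$. Taking $h=|\ph-\ph'|^{1/3}$ proves the H\"older bound in $\ph$.

The same equation gives $\frac d{ds}Y(e^s\zeta,\ph+\omega s)=O(e^{-s/2})$, locally uniformly in $\Im\zeta<0$. With \eqref{phase}, this proves the convergence and \eqref{fourier}.
\end{proof}

The next lemma computes the response of the other two modes near $y=iK$.

\begin{lemma}\label{slave}
Uniformly for $\|G\|_E\le1$, for $c$, and for $\xi\in\D$ with $|\xi|\le K^{1/10}$,
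\[
KT_0(YY^*)=\frac{YY^*}{i-c}+r(\ph)+o(1),\qquad KT_-(Y^2)=\frac{Y^2}{2i}+\tilde r(\ph)+o(1).
\]
The functions $r,\tilde r$ are uniformly bounded. For fixed $c$, the function $r$ is bilinear in $\cY$ and its conjugate, and it depends continuously on $\cY$ under locally uniform convergence. It is constant if $\cY$ has only one Fourier mode.
\end{lemma}

\begin{proof}
Let $(H,\lambda)$ be $(YY^*,\lambda_0)$ on $\D_K$, or $(Y^2,\lambda_-)$ on $\D^+$. In both cases $d(y_s)\gtrsim K\min(s,1)$. As $H$ is H\"older continuous, the proof of \eqref{heat} gives $|\partial_y^l\mathcal G_aH|\lesssim(\sqrt a+d)^{\beta-l}$ for $l\ge1$. Since $\partial_a\mathcal G_a=\frac12\partial_y^2\mathcal G_a$, we obtain
\[
K\int_0^1|(\mathcal G_{a_s}H_y-H_y)(y_s)|\,ds\lesssim K\int_0^1\min\{(Ks)^{\beta-1},s(Ks)^{\beta-3}\}\,ds\lesssim K^{-\beta}.
\]
Removing the operators $\mathcal G$ from the rest of \eqref{Tdef} changes $KT_\lambda H$ by $O(K^{-2})$. Next,
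\[
\int_0^\infty e^{-s}H_y(y_s,\ph)\,ds=\frac{H(y,\ph)-H(\lambda,\ph)}{y-\lambda}.
\]
Consequently, up to $o(1)$,
\begin{multline*}
KT_\lambda H-\frac{KH}{y-\lambda}=-\frac{KH(\lambda,\ph)}{y-\lambda}+\frac K\omega\partial_\ph^{-1}H_y(\lambda,\ph)\\
+K\int_0^\infty\big[H_y(y_s,\ph-\omega s)-e^{-s}H_y(y_s,\ph)-H_y(\lambda,\ph-\omega s)\big]ds.
\end{multline*}
By H\"older continuity in $\ph$ and Cauchy's estimates, $K$ times the last integrand is $O(s^{\beta-1}e^{-s/2})$. For fixed $s>0$, the point $y_s/K$ has a limit independent of $\xi$, and near this limit $H(K\cdot,\cdot)$ converges by Lemma \ref{outer}. By dominated convergence the right-hand side tends to the same expression formed with $\lim H(K\cdot,\cdot)$. All the assertions follow from this expression.
\end{proof}

\subsection{A rotating wave of the limit system}

\begin{proof}[\textbf{Proof of Theorem \ref{wave}}]
\emph{Step 1: Reduction to an equation in $E$.} Let $R>0$ be a constant, to be fixed in Step 3. For real $c$ put
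\[
B^++B^-=\frac{2cK}3,\qquad B^+-B^-=\frac{2(K+R)}{\sqrt3}.
\]
Since $c>\sqrt3$, we have $B^+>B^->0$ for large $K$. Write
\[
v_j=m-\tfrac12(B^++B^-)+\sqrt K\,(\vartheta^jZ+\vartheta^{-j}Z^*).
\]
If $m=m^*$ has type $0$ and $Z$ has type $1$, then $v$ is cyclic, and real on the real axis. System \eqref{lim} becomes
\begin{equation}\label{modes}
D_0m=\big(KZZ^*+\tfrac12m^2\big)_y-g,\qquad D_+Z=\big((m+iR)Z+\tfrac12\sqrt K\,Z^{*2}\big)_y.
\end{equation}

Given $G\in E$, let $Y=T_+G$. For unknown $m,S$ on $\D_K$, set
\[
Z=Y+K^{-1/2}S,\qquad H=(m+iR)Z+Y^*S^*+\tfrac12K^{-1/2}S^{*2},
\]
and consider
\begin{equation}\label{mS}
m=T_0\big(KZZ^*+\tfrac12m^2\big),\qquad S=T_+\big(\tfrac12KY^{*2}+\sqrt K\,\Pi^-H\big).
\end{equation}
We use the norm $\sup\varpi^{-\e}|\cdot|$ and let $G$ vary in a bounded set. By Lemma \ref{Tbounds}, the functions
\[
m^0=KT_0(YY^*),\qquad S^0=\tfrac12KT_+(Y^{*2})
\]
have norm $O(K^{3\e})$. By the same lemma, on the unit ball around $(m^0,S^0)$ the right-hand side of \eqref{mS} has Lipschitz constant $O(K^{3\e-1/2})$ and stays within $O(K^{6\e-1/2})$ of the centre. So for large $K$, \eqref{mS} has a unique solution in this ball. Define
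\[
\Phi_K(G,c)=\Pi^+H-\Pi^+H|_{\xi=0}\in E.
\]
If $G=\Phi_K(G,c)$, then \eqref{DT} shows that \eqref{modes} holds, with
\begin{equation}\label{gdef}
g=\frac1{2\pi}\int_\T\mathcal G_1\big(KZZ^*+\tfrac12m^2\big)_y(\lambda_0,\ph)\,d\ph.
\end{equation}

\emph{Step 2: The limit $K\to\infty$.} Let
\[
\Gamma(\ph)=\overline{\cY(-2i,\ph)},\qquad b(c)=\frac2{i-c}+\frac1{2i}.
\]
We claim that $\Phi_K$ converges in $E$, uniformly on bounded sets, to
\[
\Phi(G,c)=\tfrac12b(c)\Gamma Y^2+(r+iR)Y-(\text{the value of this expression at }\xi=0).
\]
Indeed, $\Phi$ is a bounded function of $(\xi,\ph)$ and $|\Phi_K|\lesssim K^{3\e}\varpi^{3\e}$. Both are $o(\wei\xi^{1/2})$ for $|\xi|\ge K^{1/10}$. For $|\xi|\le K^{1/10}$, Cauchy's estimates show that $\Pi^-H$ varies by $o(1)$ in $\xi$, and that $Y^*=\Gamma+o(1)$. There we also have $H=(m^0+iR)Y+Y^*S^{0*}+o(1)$, with $S^{0*}=\frac12KT_-(Y^2)$. The claim now follows from Lemma \ref{slave}.

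All these estimates remain true if $c$ is complex and the starred functions are treated as independent unknowns, subject to the reflected equations. The maps are then holomorphic. By Cauchy's estimates, $\Phi_K\to\Phi$ in $C^1$ on bounded subsets of $E\times[3,4]$, where $E$ is viewed as a real space.

\emph{Step 3: A fixed point of $\Phi$.} For $l\in3\mathbb Z$, the equation $((l+1)\mu-\mathcal A)\eta=VV'$ has at most one temperate solution, by Lemma \ref{ode}. Put
\[
t_l=C_*^{-1}\lim_{z\to-i\infty}(iz)^{(l+1)\mu}\eta(z)
\]
if the solution and the limit exist, and $t_l=0$ otherwise. These numbers depend only on $V$. Equation \eqref{burgers} gives
\begin{equation}\label{AV}
\mathcal AV=\mu V+VV',\qquad\mathcal AV'=(\mu+1)V',
\end{equation}
and in particular $t_0=-1$.

We have $\Im b/\Re b=(5+c^2)/(4c)$, so $\Im(b'/b)\ne0$ on $[3,4]$. We can therefore choose $c_0\in(3,4)$, $\alpha>0$ and $\theta$ such that
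\begin{equation}\label{choice}
b(c_0)\alpha^2e^{i\theta}=C_*,\qquad t_l\,\overline{t_{-l}}\,e^{-2il\theta}\ne1\quad\text{for all }l\in3\mathbb Z\setminus\{0\},
\end{equation}
since the second condition excludes only countably many $\theta$.

Let $\cY_0=\alpha e^{i(\ph-\theta)}(i\zeta/2)^{-\mu}$, and let $r_0$ be the constant given by the formula for $r$ at $(\cY_0,c_0)$. Fix $R$ so large that $z=\xi-iR-r_0$ lies in $\Sigma$ for all $\xi\in\D$. Define
\[
Y_0=\alpha C_*^{-1}e^{i\ph}V(z),\qquad G_0=\big(\tfrac12V(z)+r_0+iR\big)Y_0-(\text{its value at }\xi=0).
\]
By \eqref{burgers}, $D_+Y_0=\partial_\xi G_0$. The Fourier coefficients of $Y_0-T_+G_0$ are thus bounded solutions of $f''-\xi f'=ik\omega f$ on $\R$ with $k\ne0$, and they vanish. So $T_+G_0=Y_0$, and its limit profile is $\cY_0$. By \eqref{choice}, $b(c_0)\Gamma Y_0=V$. Hence $\Phi(G_0,c_0)=G_0$.

\emph{Step 4: Non-degeneracy.} We show that the differential of $G-\Phi(G,c)$ at $(G_0,c_0)$ maps $E\times\R$ onto $E$. By Lemmas \ref{outer} and \ref{slave}, the Arzel\`a-Ascoli theorem and the decay of the weight $\wei\xi^{-1/2}$, the operator $D\Phi$ is compact. The differential therefore has index $1$, and it suffices to show that its kernel has dimension at most $1$.

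Let $(\dot G,\dot c)$ be in the kernel, and denote all variations by a dot. With $l$ running over $3\mathbb Z$, write the Fourier series
\[
\dot Y=\alpha C_*^{-1}\sum\eta_l(z)e^{i(l+1)\ph},\qquad\frac{\dot b}b+\frac{\dot\Gamma}\Gamma=\sum p_le^{il\ph},\qquad\dot r=\sum\dot r_le^{il\ph}.
\]
The equation $D_+\dot Y=\partial_\xi\dot G$ becomes
\[
((l+1)\mu-\mathcal A)\eta_l=p_lVV'+\dot r_lV'.
\]
So $\eta_l$ extends to a temperate function on $\Sigma$. Let $q_l=C_*^{-1}\lim_{z\to-i\infty}(iz)^{(l+1)\mu}\eta_l$. By \eqref{AV}, subtracting $\dot r_lV'/(l\mu-1)$ from $\eta_l$ removes the last term, and it does not change $q_l$. Hence $q_l=t_lp_l$. On the other hand, \eqref{fourier} gives
\[
p_l=e^{-il\theta}\,\overline{q_{-l}}\quad(l\ne0),\qquad p_0=\overline{q_0}+\dot c\,b'/b.
\]
For $l\ne0$ we get $q_l=t_l\overline{t_{-l}}e^{-2il\theta}q_l$, so $q_l=0$ by \eqref{choice}. For $l=0$ we get $2\Re q_0=-\dot c\,b'/b$, so $\dot c=0$ and $\Re q_0=0$.

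If also $\Im q_0=0$, then $\dot\cY=0$. Then all $p_l$ and $\dot r_l$ vanish, Lemma \ref{ode} gives $\dot Y=0$, and so $\dot G=0$. Thus the functional $\Im q_0$ is injective on the kernel, as required.

\emph{Step 5: Conclusion.} By Steps 2 and 4 and the inverse function theorem, for large $K$ there are solutions $(G_K,c_K)\to(G_0,c_0)$ of $G=\Phi_K(G,c)$ at which the differential is still onto. For real $X$ we have $|\cY_0(X-i,\ph)|^2=\alpha^2e^{2\omega\arctan X}$. So \eqref{gdef} gives
\[
g\longrightarrow\frac{2\omega\alpha^2}{1+c_0^2}\,e^{2\omega\arctan c_0}>0.
\]
Fix one large $K$. Then $g>0$, and $v_\ph\not\equiv0$ because $Z$ is non-zero and has type $1$.

A function $h$ as in (ii) is bounded on $\D_K$. Add $sh$ to the flux $F(v)$, that is, add its two modes to $KZZ^*+\frac12m^2$ and to $H$. For small $s$, the implicit function theorem gives a $C^1$ family of solutions of the perturbed problem. Its derivative at $s=0$ is $O(\varpi^\e)$ on $\D_K$. This proves (ii).

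It remains to prove the bounds in (i). For real $|y|\ge1$ let $\tilde v=v+g\log|y|\one$, so that $\omega\tilde v_\ph+y\tilde v_y=v_{yy}+F(v)_y$. Consider the estimates
\[
|(y\partial_y)^j\tilde v|\le C_{j,l}|y|^{\e+(j\e-l/2)_+}\quad\text{for all }j\ge0.
\]
For $l=0$ they are Cauchy's estimates in $\D_K$. If they hold for some $l$, then
\[
(y\partial_y)^j\big(v_{yy}+F(v)_y\big)=O\big(|y|^{4\e-1+(j\e-l/2)_+}\big).
\]
Integrating along the curves $(\pm e^s,\ph+\omega s)$ gives the estimates for $l+1$. It also shows that $(y\partial_y)^j\tilde v$ is bounded when $j\e\le l/2$. Since $l$ is arbitrary, (i) follows.
\end{proof}

\subsection{Estimates uniform in the dimension}

Fix $v,g,B^\pm$ from Theorem \ref{wave}. All vector functions are now real and cyclic, and $y>-1/\delta$ is real. For small $p\in\R^2$, we consider \eqref{Eq} with $B^\pm+p_1$ and $g_p=g+p_2$ in place of $B^\pm$ and $g$. Implicit constants do not depend on $\delta$ or $p$. Put
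\[
\varrho=\wei y^{-\delta g_p},\qquad U^a_i=\exp\big(\delta(v_i-p_2\log\wei y)\big).
\]
By Theorem \ref{wave}(i), $\delta^{-1}(U^a/\varrho-\one)$ is bounded in $\mathcal S^0$. Also $0\le(1-\varrho)/\delta\le g_p\log\wei y$, and the derivative of this function is bounded in $\mathcal S^{-1}$.

Since $\omega v_\ph+yv_y+g\one\in\mathcal S^{-3/4}$ by \eqref{lim}, it follows that $\delta^{-1}\mathcal E(U^a)$ is bounded in $\mathcal S^{-3/4}$. As $\delta\to0$ it converges locally, with all $y$-derivatives, to the residual of $v-p_2\log\wei y\one$ in \eqref{lim}. That residual is a polynomial in $p$ vanishing at $p=0$. Therefore, in every seminorm of $\mathcal S^{-1/2}$,
\begin{equation}\label{res}
\delta^{-1}\mathcal E(U^a)=p\cdot e+O(|p|^2)+o(1)\quad\text{as }\delta\to0.
\end{equation}
Here $e_1=-\dot F(v)_y$ and $e_2=\one-\cL_0(\log\wei y\one)$, where $\cL_0w=\omega w_\ph+yw_y-w_{yy}-(DF(v)w)_y$.

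Because $P$ is quadratic,
\[
\delta^{-1}\mathcal E(U^a+\delta w)=\delta^{-1}\mathcal E(U^a)+\cL w-\mathcal Q(w),\qquad\mathcal Q(w)=\tfrac12(\partial_y+\delta\sigma\partial_y^2)P(w).
\]
The linear part has the form
\begin{equation}\label{Lform}
\cL w=\omega w_\ph+\delta g_pw+hw_y-\sigma\varrho(I+\delta A_2)w_{yy}+\varrho A_1w_y+\varrho\wei y^{-1}A_0w,
\end{equation}
where now $h=y+(1-\varrho)/\delta=(\sigma-\varrho)/\delta$, and the matrices $A_j$ are bounded in $\mathcal S^0$. The operator $\cL_0$ is the case $\delta=0$, $p=0$, with $\sigma=\varrho=1$ and $h=y+g\log\wei y$.

Let $M$ be a large integer, depending only on the bound for $|A_1|$. Put
\[
J=10M,\qquad k=2J,\qquad\varsigma=\frac\sigma{1+\sigma},\qquad W_j=\wei y^{2j-2M}\varsigma^M.
\]
For a weight $a(y)$, let $\|w\|_a^2=\sum_{j\le k}\int aW_j|\partial_y^jw|^2dy$. Define
\begin{align*}
\|w\|_{\mathsf H}^2&=\sup_\ph\|w\|_1^2+\int_\T\big(\|w\|_{1/\varsigma}^2+\|w_y\|_{\sigma\varrho}^2\big)d\ph,\\
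\|w\|_{\mathsf X}&=\|w\|_{\mathsf H}+\max_{j\le J}\sup\varrho^{-1}\wei y^j|\partial_y^jw|,\\
\|f\|_{\mathsf Y}&=\inf_{f=f_0+\partial_yf_1}\Big(\int_\T\big(\|f_0\|_\varsigma^2+\|f_1\|_{1/(\sigma\varrho)}^2\big)d\ph\Big)^{1/2}+\max_{j\le J}\sup\wei y^{j+1/2}|\partial_y^jf|.
\end{align*}
Note that \eqref{res} holds in $\mathsf Y$. Let $\mathsf V$ be the Hilbert space whose norm is given by the terms with $j=0$ in the integral part of $\|w\|_{\mathsf H}^2$.

Let $N_L$ denote the last term of $\|w\|_{\mathsf X}$, with the supremum restricted to $|y|\le L$. We shall use the bound
\begin{equation}\label{interp}
\wei y^j|\partial_y^jw|\lesssim\wei y^{1/4}\big(N_L+\|w\|_{\mathsf H}\big)\qquad(j\le J+2,\ |y|\le L).
\end{equation}
For $|y|\le1$ this is Sobolev's inequality. For $|y|\geq1$, parametrize the segment from $y$ to $y/2$ by $s\in[0,1]$. On it $\varsigma\gtrsim s$. By the inequalities of Hardy and Sobolev, the $C^{k-M-1}$ norm of $w$ in the variable $s$ is $O(\wei y^M\|w\|_{\mathsf H})$. Its $C^J$ norm is $O(N_L)$. Interpolation gives \eqref{interp}, since $2M/(k-M-1-J)\le1/4$.

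\begin{lemma}\label{garding}
There is $R_1$ such that, for small $\delta\ge0$ and $p$, the operator
$\cL:\{w\in\mathsf V:\cL w\in\mathsf V'\}\to\mathsf V'$
is Fredholm of index zero, and every $w\in\mathsf V$ with $\cL w\in\mathsf Y$ satisfies
\[
\|w\|_{\mathsf X}\lesssim\|\cL w\|_{\mathsf Y}+\|w\|_{L^2((-R_1,R_1)\times\T)}.
\]
\end{lemma}

\begin{proof}
\emph{Energy estimate.} Let $\cL w=f=f_0+\partial_yf_1$. Apply $\partial_y^j$, multiply by $W_j\partial_y^jw$, and integrate in $y$. Denote
\[
\mathfrak d_j=\sigma\varrho W_j|\partial_y^{j+1}w|^2,\qquad\mathfrak e_j=\varsigma^{-1}W_j|\partial_y^jw|^2.
\]
The principal part of the second order term gives at least $\frac34\mathfrak d_j$. The transport term gives $W_j|\partial_y^jw|^2$ times
\[
jh'-\frac{(hW_j)'}{2W_j}=M-\frac12+\frac M2\,\frac{\varrho-\sigma}{\sigma(1+\sigma)}+O(\wei y^{-1/2})\ge\frac M{8\varsigma}-C_M\wei y^{-1/2}.
\]
Here we used that $\varrho\ge1/2$ where $\sigma\le1$. The term $\varrho A_1\partial_y^{j+1}w$ costs at most $\frac14\mathfrak d_j+|A_1|^2\mathfrak e_j$, which is absorbed when $M$ is large.

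Next, $|W_j'/W_j|\le C_M(\delta/\sigma+\wei y^{-1})$, and the $i$-th derivative of $\sigma\varrho(I+\delta A_2)$ is $O(\delta\varrho\wei y^{1-i})$ for $i\ge1$. Hence all the other terms coming from \eqref{Lform} are bounded by
\[
C_M\big(\delta+\wei y^{-1/2}\big)\sum_{i\le j}\big(\sqrt{\mathfrak d_j\mathfrak e_i}+\mathfrak e_i\big).
\]
Take $R_1$ large and $\delta$ small. Young's inequality and summation over $j$ give
\[
\omega\frac d{d\ph}\|w\|_1^2+\frac12\big(\|w_y\|_{\sigma\varrho}^2+\|w\|_{1/\varsigma}^2\big)\lesssim\|f_0\|_\varsigma^2+\|f_1\|_{1/(\sigma\varrho)}^2+\|w\|_{H^k(-R_1,R_1)}^2.
\]
Interpolating the last term between $L^2$ and $H^{k+1}$ and using periodicity, we obtain the required bound for $\|w\|_{\mathsf H}$.

To justify the computation at level $j$, suppose first that $\mathfrak e_j$ is integrable. Use interior regularity, and cut off near the two ends with functions whose derivatives are $O(\delta/\sigma+\wei y^{-1})$. The errors are bounded by tails of $\iint\mathfrak e_j$. This covers $j=0$. For $j\ge1$, first multiply $W_j$ by $\min(1,\sigma/s)^2\min(1,(s\wei y)^{-1})^2$. The modified $\mathfrak e_j$ is integrable because $\mathfrak d_{j-1}$ is. The extra factor changes the transport term by $O(\mathfrak e_j)$, with a constant independent of $M$ and $s$. So we may let $s\to0$.

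\emph{Fredholm property.} The estimate for $j=0$ shows that $\cL+C\chi_{(-R_1,R_1)}$ is coercive on $\mathsf V$ for large $C$. It is onto $\mathsf V'$ by Lions' form of the Lax-Milgram theorem \cite{Li}, and injective by the same estimate. Its inverse is compact into $L^2((-R_1,R_1)\times\T)$ by the Aubin-Lions lemma. So $\cL$ is Fredholm of index zero.

\emph{Pointwise estimate.} By \eqref{Lform} and \eqref{interp}, for $j\le J$ and $1\le|y|\le L$,
\[
\big|(\omega\partial_\ph+y\partial_y+\delta g_p)(y\partial_y)^jw\big|\lesssim|y|^{-1/2}\big(\|f\|_{\mathsf Y}+N_L+\|w\|_{\mathsf H}\big).
\]
Multiply by $|y|^{\delta g_p}$ and integrate along characteristics, starting from $|y|=R_2$. This gives
\[
N_L\le C(R_2)\big(\|w\|_{\mathsf H}+\|f\|_{\mathsf Y}\big)+CR_2^{-1/4}N_L.
\]
The quantity $N_L$ is finite. Fix $R_2$ large and let $L\to\infty$.
\end{proof}

The functions $v_\ph$ and $\one-v_y$ belong to $\mathsf V$ and to the kernel of $\cL_0$, because \eqref{lim} is invariant under $v\mapsto v(y-a,\ph+b)+a\one$. They are independent: the first has mean zero in $\ph$, and the second tends to $\one$ at infinity. Enlarge $R_1$ so that they are independent on $(-R_1,R_1)\times\T$. Let $\Theta w\in\R^2$ consist of the $L^2$ products of $w$ with them on this set.

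\begin{lemma}\label{inverse}
For small $\delta>0$ and $p$, and every $f\in\mathsf Y$, the problem
\[
\cL w+\ell\cdot e=f,\qquad\Theta w=0
\]
has a unique solution $(w,\ell)\in\mathsf X\times\R^2$, and $\|w\|_{\mathsf X}+|\ell|\lesssim\|f\|_{\mathsf Y}$.
\end{lemma}

\begin{proof}
The map $(w,\ell)\mapsto\cL_0w+\ell\cdot e$ has index $2$ by Lemma \ref{garding}. Its range contains all the right-hand sides in Theorem \ref{wave}(ii). These are dense in $\mathsf V'$. Indeed, they are dense in $L^2(\wei y^{-2M}dy\,d\ph)$, whose dual contains no non-zero function independent of $y$. So the map is onto, and its kernel is spanned by $(v_\ph,0)$ and $(\one-v_y,0)$.

Suppose the a priori estimate fails. Then there are sequences $\delta\to0$, $p\to0$ and solutions with $\|w\|_{\mathsf X}+|\ell|=1$ and $\|f\|_{\mathsf Y}\to0$. By the Aubin-Lions and Fatou lemmas, a subsequence converges locally in $L^2$ to an element of the above kernel with $\Theta w=0$. This element is zero, which contradicts Lemma \ref{garding}.

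So the estimate holds. The problem has index zero, and solutions in $\mathsf V$ belong to $\mathsf X$ by Lemma \ref{garding}. Existence follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{profile}}]
We first check that the symmetric bilinear map associated with $\mathcal Q$ is bounded from $\mathsf X\times\mathsf X$ to $\mathsf Y$, uniformly in $\delta$ and $p$. Write
\[
2\mathcal Q(w)=(1-\delta^2)P(w)_y+\partial_y\big(\delta\sigma P(w)_y\big).
\]
In each term of $\partial_y^{j+1}P(w)$, $j\le k$, the factor with fewer derivatives has $i\le J$ of them. It is therefore $O(\varrho\wei y^{-i}\|w\|_{\mathsf X})$. The other factor is controlled by $\|w_y\|_{\sigma\varrho}$. This bounds the integral part of the $\mathsf Y$ norm. The pointwise part follows from \eqref{interp}.

Fix a small $s>0$. For $|p|\le s$, consider
\[
\cL w+\ell\cdot e=\mathcal Q(w)-\big(\delta^{-1}\mathcal E(U^a)-p\cdot e\big),\qquad\Theta w=0.
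\]
By \eqref{res}, Lemma \ref{inverse} and the contraction principle, for small $\delta$ there is a unique solution with $\|w\|_{\mathsf X}+|\ell|\le s$. The map $p\mapsto\ell(p)$ is continuous: along a convergent sequence of parameters, any local limit of solutions is a solution in the same ball, by Fatou's lemma. By Brouwer's theorem there is $p$ with $\ell(p)=p$. For this $p$, the function $U=U^a+\delta w$ solves \eqref{Eq}. Since $s$ is arbitrary, we can arrange that $p\to0$ as $n\to\infty$.

We have $U=\varrho(\one+O(\delta))$ and $|\partial_y^jU|\lesssim\varrho\wei y^{-j}$ for $j\le J$, up to $\sigma=0$. Define $u_*$ by \eqref{ansatz}, and put
\[
a_n^\pm=2\delta(B^\pm+p_1),\qquad\kappa_n=2\gamma=2\delta g_p,\qquad\Lambda=e^{\pi/\omega}.
\]
Since $\sigma$ is a smooth function of $x$, the function $u_*$ is a classical solution also at $x=0$. The periodicity of $U$ is the stated self-similarity. For fixed $n$, the quantity $e^{\gamma\tau}\varrho$ is comparable to $(e^{-\tau}+|x|^2)^{-\gamma}$, and hence to $\rho^{-\kappa}$. The bounds on the space derivatives follow from those on $U$, and the bounds on the time derivatives from \eqref{hom}.
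\end{proof}

\section{Finite Time Blow-Up for the SKT System}\label{sec3}

We now fix a large $n$, take $x_0=0$, and place the blow-up at $t=0$. We use the Schauder theory of strongly parabolic systems \cite[Chapter VII]{LSU}.

For $l\in\{0,2\}$ and $s\in\R$, let $\|w\|_{l,s}$ be the supremum over $r>0$ of the parabolic $C^{l+1/2}$ norm of $r^{-s}w(rx,r^qt)$ on the part of its domain where $1\le\rho\le4$. On $\Omega\times[-T,0)$ we use the ordinary H\"older norm outside a fixed ball around $0$. Let
\[
\cL_*w=w_t-\Delta(DP(u_*)w).
\]
By Theorem \ref{profile}, the rescaled operators are uniformly strongly parabolic and have uniformly regular coefficients.

\begin{lemma}\label{right}
For some $\eta\in(0,\kappa)$, the operator $\cL_*$ on $\R^n\times(-\infty,0)$ has a linear right inverse $\mathcal R$ with $\|\mathcal Rf\|_{2,-\eta}\le C\|f\|_{0,-\eta-q}$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the space of functions on $\R^n$ which are bounded in $C^{2+1/2}$ on the unit ball and on all dyadic annuli rescaled to unit size. On a slab $-1\le t\le t_1<0$, the Cauchy problem with data in $\mathcal B$ and $\|f\|_{0,-q}<\infty$ has a unique solution with $\|w\|_{2,0}<\infty$. This follows from the local Schauder theory by a dyadic partition of unity, since the rescaled problems are uniform.

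For $f=0$ and data $w_0$, put $\mathcal Mw_0=w(\cdot/\Lambda,-\Lambda^{-q})$. By self-similarity,
\[
\mathcal M^jw_0=w(\Lambda^{-j}\cdot,-\Lambda^{-jq}).
\]
Fix $j$. For $|x|\ge L\geq1$ and $t\le-\Lambda^{-jq}$ we have $|w-w_0|\le C_jL^{-q}\|w_0\|_{\mathcal B}$. Take $L=L(j)$ large. The local Schauder estimate on rescaled annuli then bounds the part of $\mathcal M^jw_0$ coming from $|x|\ge2L$ by $C\|w_0\|_{\mathcal B}$, with $C$ independent of $j$. The remaining part is a compact operator, by interior smoothing. So the essential spectral radius of $\mathcal M$ is at most $1$, and its spectrum outside the closed unit disc is discrete. Choose $\eta\in(0,\kappa)$ such that the circle of radius $\Lambda^\eta$ misses the spectrum.

Now let $\|f\|_{0,-\eta-q}\le1$. Solving $\cL_*w=f$ on consecutive slabs amounts to solving
\[
w_{j+1}=\mathcal Mw_j+f_j\quad(j\in\mathbb Z),\qquad w_j=w(\Lambda^{-j}\cdot,-\Lambda^{-jq}),
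\]
where $f_j$ depends linearly on $f$ and $\|f_j\|_{\mathcal B}\le C\Lambda^{j\eta}$. The operator $\Lambda^{-\eta}\mathcal M$ is hyperbolic. Summing forwards on its stable space and backwards on its unstable space gives a solution with $\|w_j\|_{\mathcal B}\le C\Lambda^{j\eta}$. Thus $|w|\le C|t|^{-\eta/q}$.

Since $2\eta<q$, the functions $r^\eta w(rx,r^qt)$ are bounded in $L^2(\{\rho\le8\})$, uniformly in $r$. Interior estimates in backward cylinders now give $\|w\|_{2,-\eta}\le C$.
\end{proof}

Let $\chi_r(x)=\chi(x/r)$, where $0\le\chi\le1$ is smooth, equals $1$ on $B_1$ and is supported in $B_2$. Fix $r_*$ with $B_{3r_*}\subset\Omega$, and put
\[
u^a=\chi_{r_*}u_*+(1-\chi_{r_*})\one.
\]
Write the differential equations in \eqref{SKT} as $\mathcal N(u)=0$, where $\mathcal N(u)$ is $u_t$ minus the right-hand side. Let $\cL^a=D\mathcal N(u^a)$. This operator is strongly parabolic, because the components of $u^a$ are nearly equal and $a_n^\pm$ are small.

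\begin{lemma}\label{glue}
For small $T$, the problem $\cL^aw=f$ in $\Omega\times[-T,0)$, $\partial_\nu w=0$, has a linear solution operator with $\|w\|_{2,-\eta}\le C\|f\|_{0,-\eta-q}$, where $C$ does not depend on $T$.
\end{lemma}

No initial condition is imposed in this lemma.

\begin{proof}
Let $r<r_*/2$ and $T\le r^q$. Extend $\chi_rf$ to $t<-T$ as its value at $t=-T$ times a cut-off function of $(t+T)(|x|^2+T^{2/q})^{-q/2}$. This extension is bounded uniformly in $r$ and $T$. Let $w_1$ be its image under $\mathcal R$. Then
\[
\cL^a(\chi_rw_1)=f-f_2+(\cL^a-\cL_*)(\chi_rw_1),\qquad f_2=(1-\chi_r^2)f-[\cL_*,\chi_r]w_1.
\]
On $B_{2r}$, the difference $\cL^a-\cL_*$ comes only from the $d_i$ and the reaction terms. So the last term has norm at most $Cr^\kappa\|f\|_{0,-\eta-q}$. Fix $r$ with $Cr^\kappa\le1/4$.

The function $f_2$ vanishes on $B_r$. Replace $u^a$ by $(1-\chi_{r/8})u^a+\chi_{r/8}\one$, and solve the resulting regular Neumann problem with right-hand side $f_2$ and zero data at $t=-T$. The solution $w_2$ satisfies $\|w_2\|_{C^{2+1/2}}\le C_r\|f\|_{0,-\eta-q}$, and
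\[
\cL^a\big((1-\chi_{r/2})w_2\big)=f_2-[\cL^a,\chi_{r/2}]w_2.
\]
The commutator has order one and $w_2$ vanishes initially. Hence the last term has norm $o(1)\|f\|_{0,-\eta-q}$ as $T\to0$. Thus $f\mapsto\chi_rw_1+(1-\chi_{r/2})w_2$ is a right inverse up to an error of norm at most $1/2$, and a Neumann series completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We first make the residual small. Near the origin, $\mathcal N(u^a)$ consists only of the linear diffusion and reaction terms of $u_*$. Hence $\|\mathcal N(u^a)\|_{0,-q}\le C$. Away from $x=0$, it is regular up to $t=0$. For small $s>0$, let
\[
w^a(x,t)=-t\,(1-\chi_s(x))\,\mathcal N(u^a)(x,0).
\]
Both $u^a$ and $w^a$ are independent of $x$ near $\partial\Omega$. As $T\to0$, the function $w^a$ and its first two space derivatives tend to zero in the parabolic $C^{1/2}$ norm. So does $(1-\chi_s)\mathcal N(u^a)+w^a_t$. Therefore
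\[
\|\mathcal N(u^a+w^a)\|_{0,-\eta-q}\le Cs^\eta+o(1),\qquad\|D\mathcal N(u^a+w^a)-\cL^a\|=o(1)\quad\text{as }T\to0.
\]

The quadratic part of $\mathcal N$ is bounded from $\|\cdot\|_{2,-\eta}$ to $\|\cdot\|_{0,-2\eta-2}$. The latter norm controls $\|\cdot\|_{0,-\eta-q}$, because $\eta<\kappa$. Choose $s$ small, and then $T$ small. By Lemma \ref{glue} and the contraction principle there is a solution
\[
u=u^a+w^a+w\quad\text{of}\quad\mathcal N(u)=0,\quad\partial_\nu u=0\quad\text{on }\Omega\times[-T,0),
\]
with $\|w\|_{2,-\eta}$ as small as we wish. Each $u_i^a$ is comparable to $\rho^{-\kappa}$, and $\rho^{-\eta}\le C\rho^{-\kappa}$. So each $u_i$ is comparable to $\rho^{-\kappa}$.

By parabolic regularity, $u$ is smooth on $\overline\Omega\times(-T,0)$. Take $u_0=u(\cdot,-T/2)$. By the uniqueness in Theorem \ref{local}, the maximal solution with these data is $u(\cdot,t-T/2)$, and $t_{\max}=T/2$.
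\end{proof}

\appendix
\section{Proof of Lemma \ref{ode}}\label{app}

We let $\mu$ vary in $\mathcal U=\{\Re\mu>-1/4\}$, and continue the explicit solution $V=2/z$, $\mu=1$, to the imaginary axis. We use the fact that Hermite's equation $h''-zh'+jh=0$ has a non-zero solution of polynomial growth on $\R$ only if $j\in\{0,1,2,\dots\}$. That solution is a multiple of the Hermite polynomial $He_j$.

\emph{Step 1: Solutions in two sectors.} With $Q=zV'+\mu V$, equation \eqref{burgers} becomes
\[
Q'-zQ=\Big(\frac{\mu+1}z-V\Big)(Q-\mu V).
\]
For $(C,\mu)\in\C\times\mathcal U$, consider
\begin{equation}\label{inteq}
\begin{aligned}
V(z)&=C(iz)^{-\mu}-\int_z^\infty\Big(\frac tz\Big)^\mu Q(t)\,\frac{dt}t,\\
Q(z)&=-\int_z^\infty e^{(z^2-t^2)/2}\Big(\frac{\mu+1}t-V\Big)(Q-\mu V)\,dt.
\end{aligned}
\end{equation}
We integrate along $t^2=z^2+se^{-i\pi/4}$, $s\ge0$. We work on the union of the paths starting in $\{|z|>R_0,\ -9\pi/16<\arg z<\pi/8\}$. On each path $|t|^2\gtrsim|z|^2+s$, and the second integral gains a factor $|z|^{-1}$.

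Suppose $|Q|\le|z|^{-\Re\mu-1/2}$. The first line gives $V=C(iz)^{-\mu}+O(|z|^{-\Re\mu-1/2})$. The right-hand side of the second is then $O(|z|^{-\Re\mu-3/4})$, and differences are estimated in the same way. So for large $R_0$, locally uniformly in $(C,\mu)$, the contraction principle gives a solution $(V_+,Q_+)$. It is holomorphic in $(z,C,\mu)$. The same construction in the sector reflected in the imaginary axis gives $(V_-,Q_-)$.

\emph{Step 2: An analytic curve.} Let $\cZ$ be the set of $(C,\mu)$ for which $V_+=V_-$ far out on the negative imaginary axis. At such a point the two solutions form one solution $V$ on $\Sigma$.

Locally, $\cZ$ is the zero set of the single holomorphic function $(Q_+-Q_-)(-is_0)$, with $s_0$ large. Indeed, suppose this number vanishes, and let
\[
X=\sup_{s\ge s_0}s^{\Re\mu+1/2}|(Q_+-Q_-)(-is)|.
\]
Then $|(V_+-V_-)(-is)|\lesssim Xs^{-\Re\mu-1/2}$. Integrate the equation for $Q_+-Q_-$ downwards from $-is_0$, in which direction $e^{z^2/2}$ decays. This gives $X\lesssim s_0^{-3/4}X$, so $X=0$.

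The solution $2/z$ shows that $(2i,1)\in\cZ$. If $(C,1)\in\cZ$, then \eqref{burgers} integrates to $V'+\frac12V^2-zV=iC$. So $h=\exp(\frac12\int V)$ has polynomial growth and solves Hermite's equation with $j=-iC/2$. Hence the fibre of $\cZ$ over $\mu=1$ is discrete, and $\cZ$ is a closed analytic curve in $\C\times\mathcal U$. Let $\cZ_0$ be an irreducible component through $(2i,1)$. The function $\mu$ is not constant on $\cZ_0$, so all its fibres are discrete.

\emph{Step 3: The curve reaches the imaginary axis.} Remove from $\mathcal U$ the discrete set of those $\mu$ with $(0,\mu)\in\cZ_0$. On the remaining domain define
\[
\phi(\mu)=\max\{-\log|C|:(C,\mu)\in\cZ_0\},\qquad\max\emptyset=-\infty.
\]
This function is upper semicontinuous, since $\cZ_0$ is closed. Near a point where it is finite, the Weierstrass preparation theorem shows that $e^\phi$ is the largest modulus of a root of a monic polynomial with holomorphic coefficients. So $\phi$ is subharmonic, by Vesentini's theorem that the logarithm of the spectral radius of a holomorphic matrix is subharmonic \cite[Chapter 6]{Ra}.

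As $\phi\not\equiv-\infty$, the set $\{\phi=-\infty\}$ is polar, and it therefore has zero length \cite[Chapter 3]{Ra}. Hence $\cZ_0$ contains uncountably many points $(C,i\omega)$ with $C\ne0$ and $\omega>0$.

\emph{Step 4: Resonances.} Fix $k\equiv1\pmod3$. It remains to show that $\mathcal A\eta=k\mu\eta$ has a non-zero temperate solution at only countably many points of $\cZ_0$.

Put $\nu=k\mu$ and $\tilde Q=z\eta'+\nu\eta$. The equation becomes $\tilde Q'-z\tilde Q=(\nu+1-zV)\eta'-zV'\eta$. As in Step 1, it has solutions $\eta_\pm\sim(iz)^{-\nu}$ in the two sectors, holomorphic in the parameters. The Wronskian of two solutions is a multiple of $\exp\int(z-V)$. So a temperate solution is a multiple of both $\eta_+$ and $\eta_-$, and a non-zero one exists exactly when their Wronskian vanishes. This defines an analytic subset of the irreducible curve $\cZ_0$. We only have to show that it is not all of $\cZ_0$.

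If $\mathcal A\eta=\nu\eta$, then $f=\eta'+(V-z)\eta$ satisfies
\begin{equation}\label{feq}
f'=(\nu-1)\eta,\qquad f''+(V-z)f'=(\nu-1)f.
\end{equation}
Integrals below are along the real axis, indented by a large lower semicircle.

First take $\mu=1$, $V=2/z$, and let $\eta$ be temperate. If $k=1$, then $f$ is constant. Integrating $(z^2e^{-z^2/2}\eta)'=z^2e^{-z^2/2}f$ gives $f=0$, and then $\eta=0$. If $k\ne1$ and $\eta\ne0$, then $zf$ is a non-zero solution of Hermite's equation with $j=2-k$. This is impossible for $k\ge4$.

We are left with $k\le-2$, that is, $j=2-k\ge4$. Suppose that $\eta_+$ is temperate at all points of $\cZ_0$. Approach $(2i,1)$ through points with $\mu\ne1$. Let $\Psi$ be a primitive of $V$ that converges to $2\log z$, and set
\[
\chi_1=e^{\Psi/2-z^2/4},\qquad\chi_j=f\chi_1.
\]
By \eqref{burgers}, the derivative of $\frac14(V-z)^2+\frac12(V'-1)$ is $\frac12z+\frac12(\mu-1)V$. Hence, by \eqref{feq}, there is a constant $\mathsf e$ such that $\chi_1$ and $\chi_j$ are eigenfunctions of
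\[
-\partial_z^2+\tfrac14z^2+\tfrac12(\mu-1)\Psi
\]
with eigenvalues $\mathsf e$ and $\mathsf e+1-\nu$. They converge, with uniform Gaussian bounds, to non-zero multiples of $h_1$ and $h_j$, where $h_l=He_l\,e^{-z^2/4}$. Multiply the two equations by $h_1$ and $h_j$ respectively, and integrate. With $m_l=\int h_l^2\log z\big/\int h_l^2$, we find
\[
\mathsf e-\tfrac32=(\mu-1)(m_1+o(1)),\qquad\mathsf e+1-\nu-j-\tfrac12=(\mu-1)(m_j+o(1)).
\]
Since $\nu=(2-j)\mu$, subtraction gives $j-2=m_j-m_1$.

Now $\Re m_l$ is the mean of $\log|z|$ for the probability measure on $\R$ proportional to $h_l^2\,dz$. For this measure the mean of $z^2$ is $2l+1$, and for $l=1$ the mean of $z^{-2}$ is $1$. Jensen's inequality gives $\Re m_j\le\frac12\log(2j+1)$ and $\Re m_1\ge0$. Thus $j-2\le\frac12\log(2j+1)$, which is false for $j\ge4$.

The resonant points, for all $k$ together, therefore form a countable set. Any point from Step 3 outside this set proves the lemma. \qed

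\begin{thebibliography}{99}
\bibitem{A1} H. Amann, \emph{Dynamic theory of quasilinear parabolic equations II. Reaction-diffusion systems}, Differential Integral Equations 3 (1990), 13--75.
\bibitem{A2} H. Amann, \emph{Dynamic theory of quasilinear parabolic systems III. Global existence}, Math. Z. 202 (1989), 219--250.
\bibitem{Ber} A. Bertolino, \emph{Refined blow-up criteria and global solutions for triangular cross-diffusion systems}, arXiv:2607.01857.
\bibitem{BDD} H. Bouton, L. Desvillettes, H. Dietert, \emph{Global strong solutions for the triangular Shigesada-Kawasaki-Teramoto cross-diffusion system in three dimensions and parabolic regularisation for increasing functions}, arXiv:2503.08186.
\bibitem{BRZ} M. Braukhoff, C. Raithel, N. Zamponi, \emph{Partial H\"older regularity for solutions of a class of cross-diffusion systems with entropy structure}, arXiv:2204.06080.
\bibitem{CJ} L. Chen, A. J\"ungel, \emph{Analysis of a multidimensional parabolic population model with strong cross-diffusion}, SIAM J. Math. Anal. 36 (2004), 301--322.
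\bibitem{CDJ} X. Chen, E. S. Daus, A. J\"ungel, \emph{Global existence analysis of cross-diffusion population systems for multiple species}, Arch. Ration. Mech. Anal. 227 (2018), 715--747.
\bibitem{DM} L. Desvillettes, A. Moussa, \emph{Perturbative global solutions of a large class of cross diffusion systems in any dimension}, arXiv:2403.00391.
\bibitem{DH} B. Du, P. Huang, \emph{A triangle condition for the Shigesada-Kawasaki-Teramoto cross-diffusion system}, arXiv:2612.03392.
\bibitem{GMT} J. Guerand, A. Menegaki, A. Trescases, \emph{Global smooth solutions for triangular reaction-cross diffusion systems}, Bull. Sci. Math. 189 (2023).
\bibitem{HNP} L. T. Hoang, T. V. Nguyen, T. V. Phan, \emph{Self-diffusion and cross-diffusion equations: $W^{1,p}$-estimates and global existence of smooth solutions}, arXiv:1311.6828.
\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
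\bibitem{Le1} D. Le, \emph{Global existence and regularity results for large cross diffusion models on planar domains}, arXiv:1605.00043.
\bibitem{Le2} D. Le, \emph{Global existence for some cross diffusion systems with equal cross diffusion/reaction rates}, arXiv:1910.07260.
\bibitem{Li} J.-L. Lions, \emph{\'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites}, Springer, 1961.
\bibitem{LNW} Y. Lou, W.-M. Ni, Y. Wu, \emph{On the global existence of a cross-diffusion system}, Discrete Contin. Dynam. Systems 4 (1998), 193--203.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid II: Singularity formation}, Ann. of Math. 196 (2022), 779--889.
\bibitem{Mo} C. Mooney, \emph{Finite time blowup for parabolic systems in two dimensions}, Arch. Ration. Mech. Anal. 223 (2017), 1039--1055.
\bibitem{PS} M. Pierre, D. Schmitt, \emph{Blowup in reaction-diffusion systems with dissipation of mass}, SIAM J. Math. Anal. 28 (1997), 259--269.
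\bibitem{PoS} P. Pol\'a\v cik, V. \v Sver\'ak, \emph{Zeros of complex caloric functions and singularities of complex viscous Burgers equation}, J. Reine Angew. Math. 616 (2008), 205--217.
\bibitem{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge Univ. Press, 1995.
\bibitem{SKT} N. Shigesada, K. Kawasaki, E. Teramoto, \emph{Spatial segregation of interacting species}, J. Theoret. Biol. 79 (1979), 83--99.
\bibitem{SJ} J. Star\'a, O. John, \emph{Some (new) counterexamples of parabolic systems}, Comment. Math. Univ. Carolin. 36 (1995), 503--510.
\end{thebibliography}
\end{document}
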